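\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Mob}{\operatorname{Mob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{Moebius maps, contact transformations and Moebius rigidity in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Moebius rigidity problem asks whether a homeomorphism between boundaries of negatively curved
spaces which preserves cross-ratios comes from an isometry. We study it for Hadamard manifolds of
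pinched negative curvature and bounded geometry, and for maps which are not assumed to commute with
any group action.

\medskip

We show that in every dimension the conjugacy of geodesic flows attached to a Moebius homeomorphism
is a $C^\infty$ diffeomorphism preserving the contact forms, with uniform bounds on all derivatives.

\medskip

In dimension three we solve the problem for universal covers of manifolds of finite volume: every
Moebius homeomorphism between their boundaries extends to an isometry. For universal covers of closed
manifolds of any dimension, we show that a Moebius homeomorphism either extends to an isometry or is
virtually equivariant, so that the problem is equivalent to the marked length spectrum conjecture.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

Each point $x$ of a CAT(-1) space $X$ determines a visual metric $\rho_x = e^{-(.|.)_x}$ on the
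boundary $\partial X$, and all these metrics have the same cross-ratio. A homeomorphism
$f : \partial X \to \partial Y$ which preserves cross-ratios is called {\it Moebius}. The
{\it Moebius rigidity problem} asks whether such a map extends to an isometry $X \to Y$.

\medskip

Bourdon \cite{bourdon} showed that it does when $X$ is a rank one symmetric space of maximal
curvature $-1$. For proper, geodesically complete spaces, Biswas \cite{biswas1} extended $f$ to a
$(1, \log 2)$-quasi-isometry, and he treated pinched negatively curved surfaces in \cite{biswas2}.
In \cite{biswas3} he showed that $f$ always induces an isometry
$f_* : \MM(\partial X) \to \MM(\partial Y)$ between certain {\it maximal} spaces, the injective
hulls of $X$ and $Y$. The problem is then whether $f_*$ carries $X$ to $Y$.

\medskip

Two closed negatively curved manifolds have the same marked length spectrum exactly when there is an
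{\it equivariant} Moebius map between the boundaries of their universal covers (\cite{otal2},
\cite{biswas1}). The equivariant case of the problem is therefore the conjecture of Burns and Katok
\cite{burnskatok}. It was proved for surfaces by Otal \cite{otal1} and Croke \cite{croke}, when one
manifold is locally symmetric by Hamenstadt \cite{hamenstadt2} using \cite{bcg}, and for nearby
metrics by Guillarmou and Lefeuvre \cite{gl}.

\medskip

A Moebius map induces a conjugacy $h_f : T^1X \to T^1Y$ of geodesic flows \cite{biswas1}, which a
priori is only Holder continuous. For contact Anosov flows on closed manifolds, such conjugacies were
shown to be regular by Feldman and Ornstein \cite{fo} in dimension three, and by Gogolev and
Rodriguez Hertz (\cite{grh1}, \cite{grh2}) in higher dimensions under bunching assumptions. For a
general Moebius map there is no compact quotient, no periodic orbit and no recurrence to work with.
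Our first result is that none of these is needed, and neither is bunching.

\medskip

We call a complete, simply connected smooth Riemannian manifold {\it admissible} if its sectional
curvatures lie in $[-b^2, -1]$ for some $b \geq 1$ and each covariant derivative of its curvature
tensor is bounded. We show:

\begin{theorem} \label{mainthm1} Let $X, Y$ be admissible manifolds of dimension $n \geq 2$, and let
$f : \partial X \to \partial Y$ be a Moebius homeomorphism.

Then $h_f : T^1X \to T^1Y$ is a $C^\infty$ diffeomorphism which preserves the Liouville contact
forms. Each derivative of $h_f$ and of $h_f^{-1}$ is bounded, by a constant depending only on its
order, on $n$, on $b$ and on the bounds for the derivatives of the curvature.
\end{theorem}

Thus the unit sphere at a point of $X$ corresponds to a smooth family of geodesics in $Y$, and we
have to show that this family has a common point. In dimension three we measure the failure of this
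by a Gauss-Bonnet inequality, and obtain:

\begin{theorem} \label{mainthm2} Let $X, Y$ be admissible manifolds of dimension three, each of which
is the universal cover of a manifold of finite volume. Then every Moebius homeomorphism
$f : \partial X \to \partial Y$ extends to an isometry $F : X \to Y$.
\end{theorem}

No relation between the two quotients is assumed, $f$ need not be equivariant, and the pinching
constant is arbitrary. The special case of compact quotients and equivariant $f$ is the Burns-Katok
conjecture in dimension three. In other dimensions we have:

\begin{theorem} \label{mainthm3} Let $X, Y$ be universal covers of closed $n$-manifolds of curvature
at most $-1$, with deck groups $\Gamma, \Gamma'$, and let $f : \partial X \to \partial Y$ be a
Moebius homeomorphism. Then either $f$ extends to an isometry, or $f$ conjugates a subgroup of finite
index in $\Gamma$ to a subgroup of finite index in $\Gamma'$.

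In particular, Moebius rigidity for all such pairs $X, Y$ is equivalent to the Burns-Katok conjecture
in dimension $n$.
\end{theorem}

We do not settle the Moebius rigidity problem in dimensions $n \geq 4$, nor in dimension three
without quotients of finite volume. In dimension three the main inequality (Proposition
\ref{fibreineq}) holds for all admissible manifolds, and the quotients are used only to integrate it.

\medskip

The proof of Theorem \ref{mainthm1} starts from the lemma of \cite{biswas3} on maxima of derivatives
of antipodal functions, which yields one point where $h_f$ is Lipschitz along an unstable leaf. The
temporal distance, used as in \cite{fo}, \cite{liverani} and \cite{grh1}, turns this into $C^1$
regularity on an open set. We reach higher regularity there by a nonlinear version of Journ\'e's lemma
\cite{journe}, and spread it to all of $T^1X$ by a contraction estimate for high derivatives, in the
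spirit of de la Llave's bootstrap \cite{delallave}.

\medskip

The proof of Theorem \ref{mainthm2} is modelled on Croke's argument for surfaces \cite{croke}, which
compares the speed of a focal point with the total curvature of a caustic. In dimension three there
are two focal points, and a cancellation has to be found between them. It comes from the
zero-dimensional persistence of distance functions (see \cite{eh}), paired with the Einstein tensor.

\section{Moebius maps and geodesic conjugacies.}

Until the end of section 7, $X$ and $Y$ are admissible, $m = n-1$, and $f$ is a Moebius homeomorphism,
by which we identify the two boundaries. Constants depend only on the data listed in Theorem
\ref{mainthm1}, unless we say otherwise. In particular they do not depend on $f$.

\medskip

We recall the following from \cite{biswas3}. The visual metrics of $X$ and of $Y$ are points of the
proper, geodesic, Gromov hyperbolic space $\MM(\partial Y)$. This embeds $X$ and $Y$ isometrically,
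and every point of $\MM(\partial Y)$ lies within a bounded distance of $Y$. Any two points
$\rho_1, \rho_2$ of this space have a positive continuous derivative $d\rho_2/d\rho_1$ on the
boundary, which obeys the chain rule and satisfies
\begin{equation} \label{gmvt}
\rho_2(\xi,\eta)^2 = \frac{d\rho_2}{d\rho_1}(\xi) \frac{d\rho_2}{d\rho_1}(\eta) \rho_1(\xi,\eta)^2 .
\end{equation}
For two points of the same manifold, the logarithm of the derivative is the Busemann cocycle. We have
$\rho_x(\xi,\eta) = 1$ exactly when $x$ lies on the geodesic $(\eta,\xi)$.

\begin{lemma}[\cite{biswas3}, section 2] \label{maxmin} The maximum and the minimum of
$d\rho_2/d\rho_1$ have product $1$. If the maximum is attained at $\xi$ and $\rho_1(\xi,\eta) = 1$,
then the minimum is attained at $\eta$, and $\rho_2(\xi,\eta) = 1$.
\end{lemma}

We write $g^t$ for both geodesic flows, $\alpha$ for both contact forms, and $W^u, W^s$ for the strong
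unstable and stable foliations, with tangent spaces $E^u, E^s$. Each leaf carries the metric of the
corresponding horosphere, so that $e^t |a| \leq |Dg^t a| \leq e^{bt}|a|$ for $a \in E^u$ and
$t \geq 0$. When a base point $q$ is understood and $u \in W^u(q)$, we write $|u|$ for the distance
from $q$ to $u$ in the leaf. If $|u|$ is small, $\bar u \in E^u(q)$ denotes the preimage of $u$ under
the exponential map of the leaf. We use the same notation for $s \in W^s(q)$.

\medskip

The following consequences of bounded geometry and uniform hyperbolicity are standard (see \cite{hps},
and chapter 7 of \cite{pps}). About each $q$ there is a Darboux chart
$(z,t) \in \R^{2m} \times \R$, of uniform size and with uniformly bounded derivatives. In it
$\alpha = dt + \lambda$, where $\lambda$ is a fixed primitive of the standard symplectic form on
$\R^{2m}$, and the flow is translation in $t$. Local leaves project to Lagrangian discs in $\R^{2m}$,
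which we call {\it $u$-plaques} and {\it $s$-plaques}. They have uniformly bounded derivatives of each
order, they form two uniformly transverse continuous foliations, and their tangent planes are
uniformly Holder of some exponent $\theta \in (0,1)$.

\begin{definition} {\bf (Geodesic conjugacy, \cite{biswas1})} Let $q \in T^1_xX$ have backward and
forward endpoints $\eta, \xi$. Then $h(q) = h_f(q)$ is the unit vector with the same endpoints whose
footpoint $y \in Y$ satisfies $\frac{d\rho_y}{d\rho_x}(\xi) = 1$.
\end{definition}

By (\ref{gmvt}) the derivative also equals $1$ at $\eta$. So $h$ is a homeomorphism which commutes
with the flows and with the flip $q \mapsto -q$, and which preserves $W^u$ and $W^s$. Its inverse is
$h_{f^{-1}}$.

\begin{lemma} \label{holder} If $u \in W^u(q)$ and $|u| \leq 1$, then $|hu| \leq C|u|^{1/b}$. The same
holds for stable leaves and for $h^{-1}$. In particular $h$ and $h^{-1}$ are uniformly continuous.
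\end{lemma}

\pf Let $\xi'$ be the forward endpoint of $u$, and put
$\delta(q,u) = \rho_x(\xi,\xi')/\rho_x(\eta,\xi')$. This is Hamenstadt's distance on the horosphere
\cite{hamenstadt1}. By (\ref{gmvt}) it is preserved by $h$ and multiplied by $e^t$ under $g^t$. By
comparison with constant curvature \cite{hi}, $\delta = 1$ implies $1/C \leq |u| \leq C$. Flowing to
the time at which $\delta = 1$ gives $\delta^b/C \leq |u| \leq C\delta$ for $\delta \leq 1$, and shows
that $\delta$ is bounded when $|u| \leq 1$. The estimate follows. The other cases follow by symmetry,
and uniform continuity follows from the local product structure. $\diamond$

\medskip

Let $z_u, z_s \in \R^{2m}$ lie on the $u$-plaque and the $s$-plaque of $z$, within a small distance
$r$ of $z$. Let $z'$ be the intersection of the $s$-plaque of $z_u$ with the $u$-plaque of $z_s$. The
sides of the quadrilateral $z, z_u, z', z_s$ have directions within $O(r^\theta)$ of the two tangent
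planes at $z$. Hence
\begin{equation} \label{corner}
z' = z_u + z_s - z + O(r^{1+\theta}).
\end{equation}

\begin{lemma} \label{temporal} Let $\omega = d\alpha$, let $u \in W^u(q)$, $s \in W^s(q)$, and suppose
$r = \max(|u|,|s|,|hu|,|hs|)$ is small. Then
$$
\left| \omega(\bar u, \bar s) - \omega(\overline{hu}, \overline{hs}) \right| \leq C r^{2+\theta}.
$$
\end{lemma}

\pf The local leaves $W^s(u)$ and $W^u(s)$ meet a common orbit, at two points which differ by a time
$\Delta$, the temporal distance. It is preserved by $h$. Since $\alpha$ vanishes on leaves, $\Delta$
is, up to a universal sign, the integral of $\lambda$ around the projected quadrilateral. This loop has
length $O(r)$, and by (\ref{corner}) it is within $O(r^{1+\theta})$ of the parallelogram spanned by
the projections of $\bar u$ and $\bar s$. So $\pm\Delta = \omega(\bar u,\bar s) + O(r^{2+\theta})$,
and likewise in $Y$. $\diamond$

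\section{Points of differentiability of the conjugacy.}

For $0 < r \leq 1$ put
$$
L(q,r) = \max\left(1, \ \frac{1}{r} \sup \{ |hu| \ : \ u \in W^u(q), \ |u| \leq r \} \right).
$$
For fixed $r$ this is a uniformly continuous function of $q$. We first show that a moderate bound at
one scale controls all smaller scales.

\begin{lemma} \label{selfimprove} There are $\epsilon_0, C > 0$ with the following property. Suppose
$L(q,r) \leq L$ and $L^3 r^\theta \leq \epsilon_0$. Then $L(q,r') \leq 2L$ for all $r' \leq r$, and
there is a linear map $A : E^u(q) \to E^u(hq)$ such that
\begin{align*}
|\overline{hu} - A\bar u| & \leq CL^3 |u|^{1+\theta} && \hbox{for } u \in W^u(q), \ |u| \leq r, \\
|s| & \leq CL|hs| && \hbox{for } s \in W^s(q), \ |hs| \leq r.
\end{align*}
\end{lemma}

\pf We first work at a single scale $r$, assuming only that $\Lambda^3 r^\theta$ is small, where
$\Lambda = L(q,r)$. The form $\omega$ is a uniformly nondegenerate pairing of $E^u$ with $E^s$.

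\medskip

We claim that $|hs| \leq r$ implies $|s| \leq C_1\Lambda r$, for a suitable constant $C_1$. The set
of such $s$ is connected and contains $q$. So if the claim fails, it contains a point with
$|s| = C_1 \Lambda r$. Choose $u$ with $|u| = r$ and $\omega(\bar u,\bar s) \geq |u||s|/C$. Lemma
\ref{temporal} gives
$$
C_1 \Lambda r^2/C \leq C\Lambda r^2 + C(C_1\Lambda r)^{2+\theta}.
$$
This is impossible if $C_1$ is chosen large and then $\Lambda^3r^\theta$ is small enough.

\medskip

Let $e_1, \dots, e_m$ be an orthonormal basis of $E^s(hq)$, and choose $s_j$ with
$\overline{hs_j} = re_j$. Define $A_r$ by $\omega(A_r a, e_j) = \omega(a, \bar s_j)/r$. By the claim
and Lemma \ref{temporal},
\begin{equation} \label{onescale}
|\overline{hu} - A_r \bar u| \leq C\Lambda^3 r^{1+\theta} \quad \hbox{for } |u| \leq r.
\end{equation}
It follows that $\|A_r\| \leq \Lambda + C\Lambda^3r^\theta$, and then that
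$L(q,r') \leq \Lambda + C\Lambda^3r^\theta$ for $r/2 \leq r' \leq r$.

\medskip

Now apply this successively at the scales $2^{-j}r$. As long as $L(q,\cdot)$ stays below $2L$, its
total increase is at most $8CL^3r^\theta\sum_j 2^{-j\theta}$, which is less than $1$ if $\epsilon_0$
is small. So $L(q,r') \leq 2L$ for all $r' \leq r$, and the claim and (\ref{onescale}) hold at every
scale $r' \leq r$. In particular $\|A_{r'} - A_{r'/2}\| \leq CL^3 r'^\theta$. The maps $A_{2^{-j}r}$
therefore converge to a map $A$ with the required property. $\diamond$

\begin{definition} {\bf (Regular points)} A point $q$ is {\it $L$-regular} if $|hu| \leq L|u|$ for all
$u \in W^u(q)$ with $|u| \leq 1/L$, and the same holds for $h^{-1}$ at $hq$. It is {\it regular} if it
is $L$-regular for some $L$.
\end{definition}

\begin{prop} \label{onepoint} There exists a regular point.
\end{prop}

\pf Choose any $x \in X$ and $y \in Y$. Let $\xi$ be a maximum point of $d\rho_x/d\rho_y$, and let
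$\eta$ satisfy $\rho_y(\xi,\eta) = 1$. By Lemma \ref{maxmin}, $x$ lies on the geodesic $(\eta,\xi)$ of
$X$, and the derivative at $\eta$ is the reciprocal of the maximum. Then (\ref{gmvt}) gives
\begin{equation} \label{gpineq}
(\eta|\xi')_y \leq (\eta|\xi')_x \quad \hbox{for all } \xi'.
\end{equation}
Let $v \in T^1_xX$ and $w \in T^1_yY$ point to $\xi$, so that $w = g^t h v$ for some $t$. Let
$u \in W^u(v)$ be near $v$, with forward endpoint $\xi'$. The distance $D$ from $x$ to $(\eta,\xi')$
is comparable to $|u|$, and comparison with constant curvature gives
$$
\cosh D \leq e^{(\eta|\xi')_x} \leq (\cosh bD)^{1/b}.
$$
Thus $(\eta|\xi')_x$ is comparable to $|u|^2$. Likewise $(\eta|\xi')_y$ is comparable to $|g^thu|^2$.
By (\ref{gpineq}), $L(v,r)$ is bounded as $r \to 0$.

\medskip

So for some small $r$ we have $L(q,r)^3r^\theta < \epsilon_0$ at $q = v$, and hence for all $q$ near
$v$. By Lemma \ref{selfimprove}, the restriction of $h$ to a small disc about $v$ in $W^u(v)$ is
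Lipschitz and everywhere differentiable. Its image is open in $W^u(hv)$, so by the area formula its
derivative is invertible at some point $q$. The inverse homeomorphism is then differentiable at $hq$,
and $q$ is regular. $\diamond$

\section{Smoothness near a regular point.}

Let $q$ be $L$-regular. In this section constants may also depend on $L$. In Darboux charts centred at
$q$ and $hq$ we have
$$
h(z,t) = (\bar h(z), t + \chi(z)),
$$
where $\bar h$ is a local homeomorphism of $\R^{2m}$ which preserves both families of plaques.

\begin{lemma} \label{cone} On a ball of uniform radius, $\bar h$ is a symplectic diffeomorphism with
bounded $C^{1+\theta}$ norm.
\end{lemma}

\pf Choose $r \leq 1/L$ with $(2L)^3r^\theta \leq \epsilon_0$. By uniform continuity,
$L(q',r) \leq 2L$ for all $q'$ in a ball of uniform radius about $q$, and likewise for $h^{-1}$. So
Lemma \ref{selfimprove} applies to $h$ at $q'$ and to $h^{-1}$ at $hq'$. Its last assertion, for
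$h^{-1}$, shows that $h$ is also Lipschitz at $q'$ along $W^s$. Using the flip, we may therefore apply
the Lemma to stable leaves too. Thus $h$ has derivatives at $q'$ along both leaves, with errors of
order $1+\theta$.

\medskip

Every $z'$ near a point $z$ is the fourth corner of a quadrilateral of size comparable to $|z'-z|$.
Applying (\ref{corner}) in $X$ and in $Y$, we obtain linear maps $D(z)$ with
$$
|\bar h(z') - \bar h(z) - D(z)(z'-z)| \leq C|z'-z|^{1+\theta}.
$$
Hence $\bar h$ is $C^{1+\theta}$. Its derivative preserves the two Lagrangian tangent planes, and by
Lemma \ref{temporal} it preserves the pairing between them. So it is symplectic. $\diamond$

\medskip

We will apply the next Lemma to a generating function of $\bar h$. We write
$p = (p_1,p_2) \in \R^m \times \R^m$, and we let $D(p,r)$ be the product of the balls of radius $r$
about $p_1$ and $p_2$. Put $D_r = D(0,r)$. A {\it horizontal leaf} is a $C^1$ graph
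$p_2 = \beta(p_1)$ over $|p_1| \leq 1$, and its {\it transverse variable} is $p_2$. A {\it vertical
leaf} is defined symmetrically. The point of the Lemma is that the leaves are only $C^1$.

\begin{lemma} \label{journe} Fix an integer $d \geq 2$, a constant $M$, and invertible symmetric
matrices $Q_1, Q_2$. There are $\epsilon, C > 0$ such that the following holds.

Let $\|k\|_{C^2(D_2)} \leq \epsilon$. Suppose that each point of $D_1$ lies on a horizontal and on a
vertical leaf of slope at most $\epsilon$. Suppose that for each of these leaves $P$ there is a
function $k_P$ with $\|k_P\|_{C^{d+2}(D_2)} \leq M$ such that

\noindent (1) $k_P = k$ and $dk_P = dk$ at all points of $P$;

\noindent (2) the Hessian of $k_P$ in the transverse variable $p_i$ is within $\epsilon$ of $Q_i$ on
$D_2$.

Then $k$ is $C^d$ on $D_{1/2}$, with norm at most $C$.
\end{lemma}

\pf Put $\gamma = d + 1/2$. Let $p \in D_{3/4}$ and let $r$ be small. Suppose that $\Pi$ is a
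polynomial of degree at most $d$, with coefficients bounded by a small number $\sigma \geq \epsilon$,
and that $e = k - \Pi$ satisfies $|e| \leq r^\gamma$ on $D(p,r)$. We will improve this approximation
at a smaller scale. Put $\delta = \sigma + r^{1/2}$. Since $|D^2e| \leq C\sigma$, interpolation gives
\begin{equation} \label{gradest}
|de|^2 \leq Cr^\gamma(\sigma + r^{\gamma-2}) \leq C\delta r^\gamma \quad \hbox{on } D(p,r/2).
\end{equation}

Let $P = \{p_2 = \beta(p_1)\}$ be one of the horizontal leaves meeting $D(p,r/4)$, and put
$\phi = k_P - \Pi$. On $P$ we have $\phi = e$ and $d\phi = de$. By (2) and the implicit function
theorem, the equation $\partial_{p_2}\phi = 0$ defines a graph $p_2 = \beta^*(p_1)$ near this part of
$P$, with bounded $C^{d+1}$ norm and with $|\beta - \beta^*| \leq C|de|$. As $\beta^*(p_1)$ is a
critical point of $\phi(p_1,\cdot)$,
$$
|e(p_1,\beta(p_1)) - \phi(p_1,\beta^*(p_1))| \leq C|de|^2 .
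$$
By (\ref{gradest}) and Taylor's formula for $\phi(p_1,\beta^*(p_1))$, the function $e$ agrees on this
part of $P$ with a polynomial in $p_1$ of degree at most $d$, up to an error $C\delta r^\gamma$. The
same argument applies to vertical leaves.

\medskip

Consider $E(z) = r^{-\gamma}e(p+rz)$. It is bounded by $1$, and along each rescaled leaf it is within
$C\delta$ of a polynomial, whose coefficients must be bounded. Joining two points of $D_{1/4}$ by a
horizontal and a vertical leaf, we get $|E(z)-E(z')| \leq C(|z-z'| + \delta)$. The slopes are at most
$\delta$. So on each plane $z_1 = \hbox{const}$ or $z_2 = \hbox{const}$ in $D_{1/4}$, the function $E$
is within $C\delta$ of a polynomial of degree at most $d$. Fix interpolation nodes $a_i$ in the ball
of radius $1/4$ for such polynomials, with Lagrange basis $\ell_i$. Then
$$
E(z_1,z_2) = \sum_i \ell_i(z_1) E(a_i,z_2) + O(\delta),
$$
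so $E$ is within $C\delta$ of a polynomial of degree at most $2d$ with bounded coefficients.
Discarding the terms of degree greater than $d$ leaves an error at most $C(\delta + \varrho^{d+1})$ on
$D_\varrho$. Fix a small $\varrho \leq 1/4$. For $\delta$ small enough this error is at most
$\varrho^\gamma$. We have found a polynomial $\Pi'$ of degree at most $d$ with
$$
|k - \Pi'| \leq (\varrho r)^\gamma \ \hbox{ on } D(p,\varrho r), \qquad
|\Pi' - \Pi| \leq Cr^\gamma \ \hbox{ on } D(p,r).
$$
The coefficients of $\Pi'-\Pi$ are at most $Cr^{\gamma-d} = Cr^{1/2}$.

\medskip

Choose $r_0$ small and put $\epsilon = r_0^\gamma$. We can start with $r = r_0$ and $\Pi = 0$, and
iterate indefinitely, because all coefficients remain at most $Cr_0^{1/2}$. So on every $D(p,r)$ with
$r \leq r_0$, the function $k$ is within $Cr^\gamma$ of a polynomial of degree at most $d$. By
Campanato's characterization of Holder spaces, $k$ is bounded in $C^{d+1/2}(D_{1/2})$. $\diamond$

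\begin{prop} \label{localsmooth} For each $L$ and each integer $N \geq 2$ there are $r, C > 0$ such
that, if $q$ is $L$-regular, then $h$ is a $C^N$ diffeomorphism on $B(q,r)$, and both it and its
inverse have $C^N$ norm at most $C$.
\end{prop}

\pf After linear symplectic changes of coordinates, we may assume that $D\bar h(0)$ is the identity,
and that the tangent planes $E^u, E^s$ of the plaques through $0$ are the two factors of
$\R^m \times \R^m$. Give $\R^{2m} \times \R^{2m}$ the difference of the two symplectic forms. The
diagonal, $E^u \times E^u$ and $E^s \times E^s$ are Lagrangian subspaces. Choose a Lagrangian subspace
transverse to all three, and use it as the fibre of a linear symplectic identification of
$\R^{2m} \times \R^{2m}$ with the cotangent bundle of the diagonal.

\medskip

Near the origin, the graph of $\bar h$ is then the graph of $dk$, where $k$ is $C^{2+\theta}$ and
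vanishes to second order at $0$. Let $P$ be a $u$-plaque passing near $0$, and let $P'$ be the
corresponding plaque for $Y$. Then $P \times P'$ is a smooth Lagrangian submanifold whose tangent planes
are near $E^u \times E^u$. So it is the graph of $dk_P$, where $k_P$ has uniformly bounded derivatives
of each order.

\medskip

The two graphs both contain $\{(z,\bar hz) : z \in P\}$. The projection of this set to the diagonal is
a $C^1$ graph of small slope over $E^u$. On it $dk_P = dk$, and we choose the additive constant so that
$k_P = k$ there. The Hessian of $k_P$ is close to the quadratic form whose differential has graph
$E^u \times E^u$. The kernel of this form is the intersection of $E^u \times E^u$ with the diagonal, so
the form is nondegenerate in the transverse variable. The same statements hold for $s$-plaques.

\medskip

Replace $k(p)$ by $\tau^{-2}k(\tau p)$, and rescale each $k_P$ in the same way. For $\tau$ small,
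depending on $L$ and $N$, the hypotheses of Lemma \ref{journe} hold with $d = N+1$. Hence $\bar h$ is
bounded in $C^N$ on a ball of uniform radius.

\medskip

Finally, $\alpha$ vanishes on leaves, so $d\chi = \lambda - \bar h^*\lambda$ along every plaque. The
form on the right is closed. A primitive of it differs from $\chi$ by a function which is constant on
all plaques of both families, and hence is constant. So $\chi$ is also bounded in $C^N$. The bound for
the inverse follows since $\bar h$ is symplectic. $\diamond$

\section{Smoothness of the geodesic conjugacy.}

Fix an integer $N \geq 2$ with $2e^b2^{-N} \leq 1/4$, and a small $r_0 > 0$. Let $H_q$ be the map
$\bar u \mapsto \overline{hu}$ on the ball of radius $r_0$ in $E^u(q)$. Put $a(q) = \sup |D^NH_q|$,
with $a(q) = \infty$ if $H_q$ is not $C^N$.

\begin{lemma} \label{contraction} There is a constant $C_0$ such that $a(g^1q) \leq a(q)/2 + C_0$ for
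all $q$.
\end{lemma}

\pf Assume that $a = a(q)$ is finite. We have $H_{g^1q} = \Psi \circ H_q \circ \Phi$, where $\Phi$ and
$\Psi$ represent $g^{-1}$ and $g^1$ in exponential charts of the leaves. They have uniformly bounded
derivatives, and $\|D\Phi\| \leq 1/2$, $\|D\Psi\| \leq 2e^b$ if $r_0$ is small.

\medskip

Differentiate $N$ times. The only term containing $D^NH_q$ has norm at most $a/4$. Each other term is
bounded by $C\prod_{i=1}^k \|D^{n_i}H_q\|$, where $1 \leq n_i \leq N-1$ and $\sum n_i \leq N$. By Lemma
\ref{holder}, $H_q$ is uniformly bounded in $C^\beta$ for $\beta = 1/(b+1)$. The interpolation
inequality for Holder norms gives
$$
\|D^lH_q\| \leq C(1+a)^{(l-\beta)/(N-\beta)}, \quad 1 \leq l \leq N.
$$
In each product the exponents add up to at most $\nu = (N-2\beta)/(N-\beta) < 1$, both when $k = 1$ and
when $k \geq 2$. Thus $a(g^1q) \leq a/4 + C(1+a)^\nu \leq a/2 + C_0$. $\diamond$

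\medskip

\noindent{\bf Proof of Theorem \ref{mainthm1}:} Let $U$ be the set of regular points. By Proposition
\ref{localsmooth}, it is the set of points near which $h$ is a $C^N$ diffeomorphism. So it is open, and
invariant under the flow and the flip. By Proposition \ref{onepoint} it is not empty.

\medskip

Let $q \in U$. Since $g^{-j}$ contracts unstable leaves, $a(g^jq)$ is finite for large $j$. By Lemma
\ref{contraction}, $a(g^jq) \leq 3C_0$ for all large $j$. The same reasoning applies to $h^{-1}$. So
there is a constant $L_0$, {\it independent of $q$}, such that $g^jq$ is $L_0$-regular for all large
$j$. By Proposition \ref{localsmooth}, there is a uniform $r > 0$ with $B(g^jq,r) \subset U$ for all
large $j$.

\medskip

If $q' \in W^s(q)$, then $g^jq'$ eventually lies in this ball, so $q' \in U$. Thus $U$ is a union of
stable leaves and, by the flip, also a union of unstable leaves. By the local product structure its
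complement is open. Hence $U = T^1X$.

\medskip

To obtain uniform bounds at a point $q$, apply the above to $-q$. It shows that for all large $j$, the
$C^N$ norm of $h$ on $B(g^{-j}q,r)$ is uniformly bounded. So $a(g^{j_0-j}q) \leq C$ for a uniform
$j_0$, and Lemma \ref{contraction} gives $a(q) \leq C + 2C_0$. The same holds for $h^{-1}$. All points
are therefore $L_1$-regular for a uniform $L_1$, and Proposition \ref{localsmooth} bounds the
derivatives of every order.

\medskip

Finally, $Dh$ preserves $E^u \oplus E^s = \ker\alpha$ and the generator of the flow, so
$h^*\alpha = \alpha$. $\diamond$

\section{Focal times and a Gauss-Bonnet inequality.}

In this section and the next, $n = 3$. We write the Jacobi equation in a parallel normal frame as
$J'' = \kappa J$, where $\kappa$ is symmetric and $\kappa \geq I$.

\medskip

For $v \in T^1_xX$, let $\gamma_v$ be the geodesic of $Y$ with initial vector $h(v)$. Differentiating
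in $v$, with $x$ fixed, gives a Jacobi tensor
$$
J_v(t) : v^\perp \to \gamma_v'(t)^\perp .
$$
It takes normal values, and $J_v^TJ_v'$ is symmetric, because $h$ preserves $\alpha$. The
{\it focal times} of $v$ are the times at which $J_v(t)$ has a kernel, counted with the dimension of
the kernel.

\begin{lemma} \label{focal} Each $v$ has exactly two focal times $t_1(v) \leq t_2(v)$. They are
continuous in $v$ and uniformly bounded. For $t > t_2$ the operator $J_v'(t)J_v(t)^{-1}$ is positive
definite.

Choose a basis $e_1, e_2$ of $v^\perp$ with $J_v(t_i)e_i = 0$ and $|J_v'(t_i)e_i| = 1$, these two unit
vectors being orthogonal if $t_1 = t_2$. Put
$$
\mu(v) = \frac{1}{|e_1 \wedge e_2|}, \qquad T(v) = t_1(v) + t_2(v).
$$
Then $T$ has a uniformly bounded derivative $\dot T$ along the geodesic flow, and
\begin{equation} \label{orbitineq}
\dot T \geq 2(1 - \mu).
\end{equation}
\end{lemma}

\pf Consider first a geodesic in either manifold. Its unstable and stable Jacobi fields satisfy
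$a' = U^+a$ and $\sigma' = -U^-\sigma$, where $U^\pm$ are symmetric and $I \leq U^\pm \leq bI$. Put
$U = U^+ + U^-$. A Lagrangian space of Jacobi fields transverse to the stable fields consists of the
fields $a - \sigma(a)$, with $a$ unstable. It is determined by the quadratic form
$$
P(a) = \langle a, U\sigma(a) \rangle ,
$$
which is a Wronskian and so is independent of time. The space of fields vanishing at time $t$
corresponds to $P_t(a) = \langle a(t), U(t)a(t) \rangle$. The Riccati equations for $U^\pm$ give
\begin{equation} \label{pdot}
\dot P_t(a) = |U(t)a(t)|^2 = |(a - \sigma(a))'(t)|^2 .
\end{equation}
In particular $2P_t \leq \dot P_t \leq 2bP_t$.

\medskip

Now $Dh$ identifies the normal Jacobi fields along the geodesic of $v$ with those along $\gamma_v$. It
preserves the Wronskian and the stable and unstable fields. We get two families $P^X_s$, $P^Y_t$ of
positive forms on the same plane. The focal times of $g^sv$ are the numbers $t_i(s) - s$, where the
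$t_i(s)$ are the times at which $P^Y_t - P^X_s$ is degenerate. The two eigenvalues of this form increase
strictly with $t$, from negative to positive values. So there are exactly two such times, and they are
continuous in $v$. By Theorem \ref{mainthm1}, the forms $P^X_0$ and $P^Y_0$ are uniformly comparable,
so the focal times are uniformly bounded.

\medskip

Let $t > t_2$. For a field $J_ve = a - \sigma$, write $\sigma(t) = Sa(t)$. Since $0 < P^X_0 < P^Y_t$,
the operator $S$ is self-adjoint for the inner product $\langle \cdot, U\cdot \rangle$, with
eigenvalues in $(0,1)$. Hence at time $t$, for $e \neq 0$,
$$
\langle J_ve, J_v'e \rangle = \langle J_ve, U^+J_ve \rangle + \langle (I-S)a, USa \rangle > 0 .
$$

Let $a_i$ be the unstable component of $J_ve_i$. By (\ref{pdot}), $\dot P^Y_{t_i}(a_i) = 1$ and
$\dot P^X_0(a_i) = |e_i|^2$. First order perturbation theory gives
$(t_1+t_2)'(0) = |e_1|^2 + |e_2|^2$. This includes the case $t_1 = t_2$, where the derivative of the
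sum is the trace of $\dot P^X_0$ with respect to $\dot P^Y_{t_1}$. It is bounded, because
$\dot P^X_0(a_i) \leq 2bP^X_0(a_i) = 2bP^Y_{t_i}(a_i) \leq b$. Finally,
$$
\dot T = |e_1|^2 + |e_2|^2 - 2 \geq 2/\mu - 2 \geq 2(1-\mu). \quad \diamond
$$

\medskip

Orient $v^\perp$ and the normal planes of $\gamma_v$ so that $\det J_v(t) > 0$ for $t > t_2$.

\begin{lemma} \label{detineq} For $t \in [t_1,t_2]$ we have $\det J_v'(t) \geq \mu(v)$, and the
inequality is strict if $t_1 < t_2$.
\end{lemma}

\pf By Lemma \ref{focal}, $\det J_v' > 0$ on $(t_2,\infty)$. By continuity it is therefore enough to
prove the statement for $|\det J_v'(t)|$. If $t_1 = t_2$, there is equality by the definition of $\mu$.
So let $t_1 < t_2$, fix $t \in [t_1,t_2]$, and put $J_i = J_ve_i$ and $w_i = J_i'(t)$. We have to show
that $|w_1 \wedge w_2| > 1$.

\medskip

Let $K(s)$ be the Jacobi tensor with $K(t) = I$ and $K'(t) = 0$. Since $(K^TK)'' > 0$, the positive
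matrices $B(s) = (K^TK)^{-1}(s)$ decrease strictly from $I$ as $s$ moves away from $t$ in either
direction. The Wronskian $K^TJ_i' - K'^TJ_i$ is the constant $w_i$. This gives
$$
(K^{-1}J_i)' = Bw_i, \qquad \langle B(t_i)w_i, w_i \rangle = |J_i'(t_i)|^2 = 1 .
$$
In particular $|w_i| \geq 1$ and $J_i(t) = \int_{t_i}^t B(s)w_i \, ds$. The symmetry relation
$\langle J_1(t), w_2 \rangle = \langle w_1, J_2(t) \rangle$ becomes
$$
\int_{t_1}^{t_2} \langle B(s)w_1, w_2 \rangle \, ds = 0 .
$$
Put $\hat w_i = w_i/|w_i|$. Then $c = \langle \hat w_1, \hat w_2 \rangle$ is the average over
$[t_1,t_2]$ of $\langle (I - B(s))\hat w_1, \hat w_2 \rangle$. For $s$ strictly between $t$ and $t_i$,
the Cauchy-Schwarz inequality for the form $0 \leq I - B(s) \leq I$ gives
$$
\langle (I - B(s))\hat w_1, \hat w_2 \rangle^2 \leq \langle (I - B(s))\hat w_i, \hat w_i \rangle
< 1 - |w_i|^{-2} .
$$
So $1 - c^2 > 1/\max_i |w_i|^2$, and
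$$
|w_1 \wedge w_2|^2 = |w_1|^2|w_2|^2(1-c^2) > \min_i |w_i|^2 \geq 1. \quad \diamond
$$

\medskip

The next inequality concerns $Y$ alone. Let $\Omega \subset Y$ be a compact convex body whose boundary
$S$ is smooth, with positive definite second fundamental form $II$. For $p \in S$ let $c_p$ be the
inward normal geodesic, and let $J_p(r)$ be the Jacobi tensor along it with $J_p(0) = I$ and
$J_p'(0) = -II$. Put $\Theta(p,r) = \det J_p'(r)$.

\begin{prop} \label{gaussbonnet} Suppose that every $c_p$ has two focal times
$0 < r_1(p) \leq r_2(p)$, and that $c_p(r_2(p))$ lies in the interior of $\Omega$. Then
$$
\int_S \ \min_{r_1(p) \leq r \leq r_2(p)} \Theta(p,r) \ dA(p) \leq 4\pi .
$$
\end{prop}

\pf For $y$ in the interior of $\Omega$, let $\ell_y$ be the function $d(y,\cdot)$ on $S$. Its critical
points are the points $p$ with $y = c_p(r)$ for some $r > 0$. The critical value is then $r$, and the
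index is the number of focal times less than $r$. So $p$ is a local minimum if $r < r_1(p)$, and a
saddle if $r_1(p) < r < r_2(p)$. The value at a nondegenerate critical point continues to a smooth
function $\ell$ of $y$. Its gradient is $c_p'(r)$, and its Hessian is $J_p'J_p^{-1}$ on the normal
plane and vanishes in the direction of $c_p$. Different critical points give different gradients. So
for almost every $y$, the function $\ell_y$ is Morse, with distinct critical values.

\medskip

The hypotheses are open, and the integral is continuous, under $C^2$ perturbations of $S$. By Thom's
transversality theorem we may therefore assume that the $\ell_y$ form a generic three-parameter family
(see \cite{agv}). We use two consequences of this. First, the number of critical points of $\ell_y$ is
bounded. Second, there is a compact set $\ZZ$ in the interior of $\Omega$, of zero two-dimensional
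Hausdorff measure, such that for $y \notin \ZZ$ every critical point is nondegenerate or a fold (type
$A_2$).

\medskip

Call a saddle $p$ of $\ell_y$ {\it merging} if the two local components at $p$ of the set
$\{\ell_y < \ell_y(p)\}$ belong to different components of that set. For almost every $y$ we can define
$$
Q(y) = \sum_{\rm merging} \ell - \sum_{\rm minima} \ell, \qquad
H(y) = \sum_{\rm merging} \Hess \ell - \sum_{\rm minima} \Hess \ell,
$$
where the sums are over the merging saddles and the local minima of $\ell_y$.

\medskip

\noindent{\bf Step 1.} {\it There is a measurable function $\tau$ with $r_1 \leq \tau \leq r_2$, such
that $p$ is a merging saddle for $c_p(r)$ if $r_1(p) < r < \tau(p)$, and is not if
$\tau(p) < r < r_2(p)$.}

\medskip

The sublevel set in question is $S \cap B(c_p(r),r)$. These balls increase with $r$, and so do the two
local components at $p$. Once these components are joined in the sublevel set, they remain joined for
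larger $r$. Being joined is an open condition on $(p,r)$, which gives measurability.

\medskip

\noindent{\bf Step 2.} {\it Away from $\ZZ$, the function $Q$ is locally Lipschitz with uniformly
bounded gradient, and $\Hess Q \leq H$ in the sense of distributions.}

\medskip

Fix $y_0 \notin \ZZ$. We form a graph whose vertices are the local minima of $\ell_{y_0}$ and whose
edges are its nondegenerate saddles. To attach the edge $p$, join each of the two local components of
$\{\ell_{y_0} < \ell_{y_0}(p)\}$ to some local minimum by a path in that set. For $y$ near $y_0$ the
minima, the saddles and the paths persist. Give the edge $p$ the weight $\ell^p(y)$, its continued
critical value.

\medskip

Near a fold, $\ell_y$ has the normal form $\zeta_1^3 - \beta(y)\zeta_1 \pm \zeta_2^2$ up to an additive
function of $y$, where $\beta(y_0) = 0$ and $d\beta \neq 0$. When $\beta > 0$ there are two new
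critical points. If they are a saddle and a maximum, the saddle is not merging, since its two descending
sectors are joined around the maximum. If they are a minimum and a saddle, the saddle is merging, and it
only attaches the small component created at the new minimum to another component. This pair contributes
a constant multiple of $\max(\beta,0)^{3/2}$ to $Q$. In neither case does the fold connect two of the
old minima which were not already connected.

\medskip

By induction over the critical values, two old minima therefore lie in the same component of
$\{\ell_y < c\}$ exactly when they are joined by edges of weight less than $c$. So an old saddle is
merging exactly when the ends of its edge are not joined by lighter edges. This is Kruskal's description
of the spanning tree of least weight. Hence, near $y_0$,
$$
Q = \min_{\mathcal T} \sum_{p \in {\mathcal T}} \ell^p + R,
$$
where $\mathcal T$ runs over the spanning trees of the fixed graph, and $R$ is a sum of smooth functions
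and of multiples of functions $\max(\beta,0)^{3/2}$. The function $R$ is $C^1$, and its distributional
Hessian is integrable. A minimum of finitely many smooth functions is semiconcave, so the singular part
of its Hessian is negative semidefinite. The absolutely continuous part of $\Hess Q$ is $H$, and
$|\nabla Q|$ is at most the number of critical points. This proves Step 2.

\medskip

\noindent{\bf Step 3.} Let $\EE$ be the Einstein tensor of $Y$. It is divergence free. In dimension
three, for a unit vector $e$, the number $\EE(e,e)$ is minus the sectional curvature of $e^\perp$. So
$\EE$ is positive definite, and its restriction to the normal plane of a geodesic is the adjugate of the
$2 \times 2$ matrix $\kappa$. Therefore
\begin{equation} \label{thetaderiv}
\partial_r \Theta = \tr\left( \adj(J_p') \, \kappa \, J_p \right)
= \det J_p \cdot \tr\left( \adj(\kappa) \, J_p'J_p^{-1} \right)
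= \det J_p \cdot \langle \EE, \Hess \ell \rangle .
\end{equation}
The map $(p,r) \mapsto c_p(r)$ has Jacobian $|\det J_p(r)|$, and $\det J_p$ is positive at minima and
negative at saddles. By Step 1, (\ref{thetaderiv}) and the area formula, $\langle \EE, H \rangle$ is
integrable and
\begin{equation} \label{areaformula}
\int_\Omega \langle \EE, H \rangle = - \int_S \int_0^{\tau(p)} \partial_r\Theta \, dr \, dA
= \int_S \det II \, dA - \int_S \Theta(p,\tau(p)) \, dA .
\end{equation}

For $y$ close to $S$, the function $\ell_y$ has one local minimum and no saddle, so $Q = -d(\cdot,S)$.
Thus on $S$, $\nabla Q$ is the outward unit normal $\nu$. By Step 2,
$\operatorname{div}(\EE\nabla Q) \leq \langle \EE, H \rangle$ away from $\ZZ$. Since $\ZZ$ is compact
and has zero area, there are cutoff functions with values in $[0,1]$ which vanish near $\ZZ$, equal $1$
outside shrinking neighbourhoods of $\ZZ$, and have gradients tending to zero in $L^1$. Integrating
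against them, and using that $\nabla Q$ is bounded, we get
$$
\int_\Omega \langle \EE, H \rangle \geq \int_S \EE(\nu,\nu) \, dA = \int_S \det II \, dA - 4\pi .
$$
The last equality is the Gauss equation combined with the Gauss-Bonnet theorem for the sphere $S$.
Together with (\ref{areaformula}), this gives $\int_S \Theta(p,\tau(p)) \, dA \leq 4\pi$. $\diamond$

\section{Moebius rigidity in dimension three.}

We write $dv$ for the standard measure, of mass $4\pi$, on a unit tangent sphere.

\begin{prop} \label{fibreineq} Let $X, Y$ be admissible of dimension three, and let $f$ be a Moebius
homeomorphism. Then for every $x \in X$,
$$
\int_{T^1_xX} \dot T \, dv \geq 0,
$$
and equality implies that $t_1 = t_2$ on $T^1_xX$. If $t_1 = t_2$ on all of $T^1X$, then $f$ extends to
an isometry.
\end{prop}

\pf Choose $R$ greater than the absolute values of all focal times. By Lemma \ref{focal}, the map
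$v \mapsto \gamma_v(R)$ is an immersion of $T^1_xX$ with unit normal $\gamma_v'(R)$ and positive
definite second fundamental form. By Alexander's version of Hadamard's theorem \cite{alexander}, such a
compact hypersurface in a Hadamard manifold is embedded and bounds a convex body $\Omega$.

\medskip

Since $h$ commutes with the flip, $\gamma_v(-R) = \gamma_{-v}(R)$ also lies on $\partial\Omega$. So the
focal points lie in the interior of $\Omega$, and Proposition \ref{gaussbonnet} applies. Under the
substitution $p = \gamma_v(R)$, $r = R - t$, the measure $\Theta \, dA$ becomes
$\det J_v'(t) \, dv$. By Lemma \ref{detineq},
$$
\int_{T^1_xX} \mu \, dv \leq \int_{T^1_xX} \min_{t_1 \leq t \leq t_2} \det J_v'(t) \, dv \leq 4\pi ,
$$
and the first inequality is strict unless the open set $\{t_1 < t_2\}$ is empty. The first assertion
now follows from (\ref{orbitineq}).

\medskip

Suppose that $t_1 = t_2 = t(v)$ everywhere. The function $t$ is smooth, since it is the unique solution
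of $\tr(P^Y_t - P^X_0) = 0$, an equation which on the focal set can equally be written in terms of
$J_v$: there $J_v(t) = 0$ and $J_v'(t)$ is invertible, so the implicit function theorem applies to a
suitable matrix entry of $J_v$. On a fixed sphere $T^1_xX$, put $y(v) = \gamma_v(t(v))$. Then
$dy = \gamma_v' \, dt$. Taking the covariant exterior derivative gives $J_v'(t(v)) \wedge dt = 0$. As
$J_v'(t(v))$ has rank two, $dt = 0$. So $t$ and $y$ are constant on the sphere, and $t = 0$ because
$t(-v) = -t(v)$.

\medskip

Thus $h$ covers a surjective map $F : X \to Y$, which takes each unit speed geodesic to the unit speed
geodesic with the corresponding endpoints. So $F$ is an isometry extending $f$. $\diamond$

\medskip

To integrate this inequality when $f$ is not equivariant, we average over all Moebius maps. Let
$\Mob(\partial Y)$ be the group of Moebius homeomorphisms of $\partial Y$. By \cite{biswas3}, sections 5
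and 6, it is the isometry group of the proper space $\MM(\partial Y)$. So it is locally compact and
second countable, and it acts properly on $\MM(\partial Y)$.

\begin{lemma} \label{lattice} Let $Y$ be admissible, and let $\Gamma' \backslash Y$ be a manifold of
finite volume. Then $\Gamma'$ is a lattice in $G = \Mob(\partial Y)$.
\end{lemma}

\pf The group $G$ acts continuously on $T^1Y$ by the conjugacies $h_\sigma$, $\sigma \in G$. By Theorem
\ref{mainthm1}, it preserves the Liouville measure.

\medskip

This action is proper. Indeed, let $w \in T^1_yY$, and choose $y' \in Y$ within a bounded distance of
$\sigma_*\rho_y$. The endpoints of $h_\sigma w$ have bounded Gromov product at $y'$, so $y'$ is near the
geodesic of $h_\sigma w$. The Busemann cocycle at its forward endpoint, between $y'$ and the footpoint
of $h_\sigma w$, is also bounded. So this footpoint is within a bounded distance of $\sigma_*\rho_y$.

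\medskip

Choose a nonzero function $\phi \geq 0$ in $C_c(T^1Y)$, and a left Haar measure $d\sigma$. By properness
and left invariance, $\int_G \phi(h_\sigma^{-1}w) \, d\sigma$ is a bounded, $\Gamma'$-invariant function
of $w$. Its integral over $\Gamma' \backslash T^1Y$ is therefore finite. By unfolding, this integral is
the product of $\int \phi$ and the Haar measure of a fundamental domain for the discrete subgroup
$\Gamma'$. So $\Gamma'$ has finite covolume. $\diamond$

\medskip

\noindent{\bf Proof of Theorem \ref{mainthm2}:} Let $\Gamma \backslash X$ and $\Gamma' \backslash Y$ have
finite volume, and let $G = \Mob(\partial Y)$. By Lemma \ref{lattice}, $\Gamma' \backslash G$ carries a
finite measure $d\sigma$ of full support which is invariant under right translations.

\medskip

Write $T_{\sigma f}$ for the function $T$ associated to the Moebius map $\sigma f$. The bounds in Theorem
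\ref{mainthm1} do not depend on $\sigma$. So $Dh_{\sigma f}(v)$, and with it the focal times, depend
continuously on $(\sigma,v)$, and the functions $T_{\sigma f}$ and $\dot T_{\sigma f}$ are uniformly
bounded. For $\gamma \in \Gamma$ and $\gamma' \in \Gamma'$ we have
$$
T_{\gamma'\sigma f} = T_{\sigma f}, \qquad
T_{\sigma f}(\gamma v) = T_{\sigma (f\gamma f^{-1}) f}(v) .
$$
Since $f\gamma f^{-1} \in G$, the function
$$
\overline T(v) = \int_{\Gamma' \backslash G} T_{\sigma f}(v) \, d\sigma
$$
descends to $\Gamma \backslash T^1X$. It is bounded, and has a bounded derivative along the geodesic
flow. This derivative has integral zero for the finite, flow invariant Liouville measure:
$$
\int_{\Gamma \backslash X} \int_{\Gamma' \backslash G} \int_{T^1_xX} \dot T_{\sigma f}
\, dv \, d\sigma \, dx = 0 .
$$
By Proposition \ref{fibreineq} the innermost integral is nonnegative, so it vanishes for almost every
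$(x,\sigma)$. Hence the two focal times agree for almost every $(\sigma,v)$, and by continuity for every
$(\sigma,v)$. Taking $\sigma$ to be the identity, the last assertion of Proposition \ref{fibreineq}
shows that $f$ extends to an isometry. $\diamond$

\section{Moebius groups of closed manifolds.}

We now return to an arbitrary dimension $n \geq 2$. We will use the following three results.

\medskip

\noindent (1) A locally compact group which acts continuously and effectively on a connected manifold by
smooth diffeomorphisms is a Lie group (Bochner-Montgomery, see \cite{mz}, chapter 5).

\medskip

\noindent (2) The quotient of a non-amenable, Gromov hyperbolic, locally compact group by its maximal
compact normal subgroup is either totally disconnected, or an open subgroup of the isometry group of a
negatively curved symmetric space (\cite{ccmt}, Proposition 5.10).

\medskip

\noindent (3) The Burns-Katok conjecture holds when one of the two manifolds is locally symmetric
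(\cite{hamenstadt2}, \cite{bcg}, and \cite{otal1}, \cite{croke} for $n = 2$).

\begin{prop} \label{dichotomy} Let $\Gamma \backslash X$ be a closed manifold of curvature at most $-1$,
with $X$ simply connected, and let $G = \Mob(\partial X)$. Then either $G$ is discrete and $\Gamma$ has
finite index in it, or $X$ is a symmetric space and $G = \Isom(X)$.
\end{prop}

\pf By Theorem \ref{mainthm1}, $G$ acts effectively on $T^1X$ by smooth diffeomorphisms, so by (1) it is
a Lie group. It acts properly on the hyperbolic space $\MM(\partial X)$, on which $\Gamma$ acts
cocompactly. So $G$ is hyperbolic and non-amenable, and $\Gamma$ is a cocompact lattice in it. A compact
normal subgroup has orbits of uniformly bounded diameter, so it acts trivially on the boundary and is
trivial. If $G$ is totally disconnected, then it is discrete and $\Gamma$ has finite index.

\medskip

Otherwise, by (2), $G$ is open in $\Isom(\mathbb H)$ for a negatively curved symmetric space
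$\mathbb H$. The boundaries of $X$ and $\mathbb H$ are $G$-equivariantly homeomorphic, since both are the
boundary of $G$. The stabilizer of an ordered pair of boundary points acts by translations on the
corresponding flow line in $T^1X$, and on the corresponding geodesic of $\mathbb H$. This stabilizer is
an extension of $\R$ by a compact group, so the two translation lengths are proportional. The factor does
not depend on the pair, because $G$ is transitive on pairs. After rescaling $\mathbb H$, the manifolds
$\Gamma \backslash X$ and $\Gamma \backslash \mathbb H$ thus have the same marked length spectrum. By (3)
there is a $\Gamma$-equivariant isometry $X \to \mathbb H$. It induces the given identification of
boundaries, so $G = \Isom(X)$. $\diamond$

\medskip

\noindent{\bf Proof of Theorem \ref{mainthm3}:} Conjugation by $f$ is an isomorphism of topological
groups from $\Mob(\partial X)$ to $\Mob(\partial Y)$. If these groups are discrete, then
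$f\Gamma f^{-1}$ and $\Gamma'$ have finite index in the same group, and the second alternative holds.

\medskip

Otherwise $X$ and $Y$ are symmetric and the two groups are their isometry groups. The stabilizer $K$ of a
point $x \in X$ is compact and transitive on $\partial X$. So $fKf^{-1}$ fixes a point $y \in Y$ and is
transitive on $\partial Y$. The derivative of $f_*\rho_x$ with respect to $\rho_y$ is invariant under
this group, hence constant, and by Lemma \ref{maxmin} it equals $1$. Thus $f_*$ maps $X$ into $Y$, and by
symmetry onto $Y$. Its restriction is an isometry extending $f$.

\medskip

In the second alternative, $f$ is an equivariant Moebius map for two finite covers, which therefore have
the same marked length spectrum. If the Burns-Katok conjecture holds in dimension $n$, there is an
equivariant isometry $X \to Y$. Its boundary map agrees with $f$ on the dense set of attracting fixed
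points, and so equals $f$. Conversely, equal marked length spectra give an equivariant Moebius map, and
an isometric extension of it is equivariant. $\diamond$

\end{document}
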